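\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{tolsa}{Tolsa's Theorem}
\newtheorem*{pressure}{The Pressure Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\clC}{\overline\C}
\newcommand{\clD}{\overline\D}
\newcommand{\SSS}{\mathcal S}
\newcommand{\PP}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
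\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Bowen's dichotomy for rational and meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10, 37F35. Secondary 28A78, 30C85.}

\begin{abstract}
Let $f$ be a rational map of degree at least two, or a transcendental meromorphic function with finitely many singular values, and let $\delta(f)$ be the infimum of the $t>0$ at which its pressure is non-positive. This number is known to be the hyperbolic dimension of the Julia set. We prove that $\delta(f)>1$ unless the Julia set is totally disconnected or lies in a circle. We also prove that if $\delta(f)\le1$, then Bowen's formula holds for the whole Julia set: its Hausdorff dimension is $\delta(f)$, and its Hausdorff measure in this dimension is finite. Nothing is assumed about the singular orbits or the Fatou components.
\end{abstract}

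\maketitle

\section{Introduction}

R.~Bowen's paper \cite{Bo} contains two results on the limit set of a cocompact quasi-Fuchsian group. The first is a formula, which gives its Hausdorff dimension as the zero of a pressure function. The second is a dichotomy: the limit set is a circle or has dimension greater than $1$. For Kleinian groups, both were brought to a definitive form by C.~Bishop and P.~Jones \cite{BJ}. They showed that the Poincar\'e exponent of a non-elementary group is the dimension of its radial limit set, and that the limit set of a finitely generated group is totally disconnected, is a circle, or has dimension greater than $1$.

In iteration theory, the role of finitely generated groups is played by maps with finitely many singular values. We say that $f$ is of \emph{finite type} if it is a rational map of degree at least two or belongs to the Speiser class $\SSS$, which consists of the transcendental entire and meromorphic functions with finitely many critical and asymptotic values. For such maps the formula is known in full generality. Put
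\[
P(f,t,z)=\limsup_{n\to\infty}\frac1n\ln\sum_{w\in f^{-n}(z)}|(f^n)^*(w)|^{-t},
\]
where ${}^*$ is the spherical derivative. F.~Przytycki, J.~Rivera-Letelier and S.~Smirnov \cite{P1,PRS} for rational maps, and K.~Bara\'nski, B.~Karpi\'nska and A.~Zdunik \cite{BKZ2} for the class $\SSS$, proved that $P(f,t,z)$ has the same value $P(f,t)$ for all $z$ outside a set of dimension zero, and that
\[
\delta(f)=\inf\{t>0:P(f,t)\le0\}
\]
equals the hyperbolic dimension $\dim_{hyp}J(f)$. This is the supremum of the Hausdorff dimensions of the conformal repellers in the Julia set $J(f)$. It is also the dimension of the radial Julia set, see \cite{R}.

The number $\delta(f)$ can be smaller than $\dim_HJ(f)$. This happens for hyperbolic exponential maps \cite{McM,UZ} and for some quadratic Feigenbaum polynomials \cite{AL}. So it remains to ask when the pressure detects the dimension of the whole Julia set.

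The dichotomy has been obtained case by case. A.~Zdunik \cite{Zd} proved it for connected Julia sets of polynomials, D.~Hamilton \cite{H} for rational maps whose Julia set is a Jordan curve, and F.~Przytycki \cite{P2} for rational maps with a simply connected attracting basin. Przytycki and Zdunik \cite{PZ} treated all polynomials whose Julia set is not totally disconnected, and conjectured the dichotomy for connected Julia sets of rational maps. Y.~Gao and L.~Xu \cite{GX} have recently proved this conjecture. Their results apply to rational maps with a rotation domain or a simply connected parabolic basin. They do not cover disconnected Julia sets in general, nor the hyperbolic dimension when $J(f)=\clC$.

In the transcendental case, G.~Stallard \cite{St} showed that $\dim_HJ(f)>1$ for entire functions with a bounded singular set. In \cite{BKZ1} it was proved that $\dim_{hyp}J(f)>1$ whenever $f$ has a logarithmic tract over $\infty$. Without such a tract the inequality may fail: the Julia set of $\tan z$ is a line, and every dimension in $(0,2]$ occurs in the class $\SSS$, see \cite{BC}.

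We prove two theorems, valid for all maps of finite type.

\begin{thmA}
Let $f$ be a map of finite type with $\delta(f)\le1$. Then $J(f)$ has finite $\delta(f)$-dimensional Hausdorff measure in the spherical metric. Consequently,
\[
\dim_HJ(f)=\dim_{hyp}J(f)=\delta(f).
\]
\end{thmA}

In particular, $\dim_HJ(f)>1$ if and only if $\delta(f)>1$, and a Julia set of dimension $1$ has finite spherical length. The bound $1$ in Theorem~A is optimal. For small $\lambda>0$ the Julia set of $\lambda e^z$ has dimension $2$ by \cite{McM}, while its hyperbolic dimension tends to $1$ as $\lambda\to0$ by \cite{K}.

\begin{thmB}
Let $f$ be a map of finite type. If $J(f)$ is neither totally disconnected nor contained in a circle, then
\[
\dim_HJ(f)\ge\dim_{hyp}J(f)=\delta(f)>1.
\]
The same holds if $J(f)$ is not contained in a circle and meets some rectifiable curve in a set of positive length.
\end{thmB}

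Here a circle means a circle on the Riemann sphere. Theorem~B is the counterpart of the trichotomy of Bishop and Jones. For a rational map, a Julia set which lies in a circle and is not totally disconnected is a circle or a circular arc, since it is the image of any of its subarcs under some iterate. Some restriction on the singular values is necessary: Bishop \cite{Bi} constructed an entire function whose Julia set has finite spherical length and contains many closed curves.

The proofs do not use the classification of Fatou components. They start from the observation that, for $t=1$, the terms of the sum defining the pressure are essentially the moduli of the residues of $1/(f^n-z)$. The use of partial fractions in this context is due to Gao and Xu \cite[Lemma~3.4]{GX}, who applied it to two separated orbits in the Fatou set of a rational map. We use the expansion locally, at every point and scale, and combine it with X.~Tolsa's estimates of analytic capacity \cite{T1,T2}. The measures we work with come from the Patterson--Sullivan construction, as in \cite{Su,BKZ3}. The rescaling argument for Theorem~B is in the spirit of Zalcman's lemma \cite{Za}.

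The paper is arranged as follows. Section~\ref{sec:not} fixes the notation. Section~\ref{sec:osc} contains the main technical tool, Proposition~\ref{prop:step}, which bounds the oscillation of an iterate by a sum of residues. In Section~\ref{sec:meas} we construct measures which control these sums, and in Section~\ref{sec:A} we deduce Theorem~A. Section~\ref{sec:flat} studies the iterates near points where the Julia set has a tangent, and Section~\ref{sec:B} completes the proof of Theorem~B.

\section{Notation}\label{sec:not}

Throughout, $f$ is a map of finite type. Its Fatou set $F$ and Julia set $J$ are regarded as subsets of $\clC$. If $f$ is rational, we conjugate it so that $f(\infty)=\infty$. Thus, in all cases, the preimages of a finite point are finite. If $f$ is transcendental, then $f^n$ is defined and meromorphic outside a countable compact subset of $J$. We use freely that $J$ is infinite and completely invariant, and that the forward images of an open set meeting $J$ cover all but at most two points of $\clC$, see \cite{Ber}.

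We write $\Sing(f)$ for the finite set of critical and asymptotic values of $f$, including $\infty$ if it is such a value. The countable set $\PP$ is the union of their forward orbits.

The Euclidean disc with centre $z$ and radius $r$ is $\D(z,r)$, its closure is $\clD(z,r)$, and $\D(r)=\D(0,r)$. The symbols $d$ and $\diam_{sph}$ refer to the spherical metric $2|dz|/(1+|z|^2)$. The symbols $\dist$, $\diam$ and the Hausdorff measure $\HH^t$ refer to the Euclidean metric. Length means $\HH^1$.

For $t>0$, a function $\varphi\ge0$ on $\C$ and $z\in\C\setminus\PP$, put
\[
\LL_t\varphi(z)=\sum_{f(w)=z}\frac{\varphi(w)}{|f'(w)|^t},
\qquad\text{so that}\qquad
\LL_t^n\varphi(z)=\sum_{f^n(w)=z}\frac{\varphi(w)}{|(f^n)'(w)|^t}.
\]
We shall apply these operators mostly to the kernels
\[
k_{y,s}(w)=\frac{s}{(s+|w-y|)^2},\qquad y\in\C,\ s>0.
\]

\section{Oscillation of iterates and sums of residues}\label{sec:osc}

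We begin with the result from harmonic analysis that we need. Let $\gamma$ denote analytic capacity, extended to Borel sets as the supremum over compact subsets. Points have capacity zero, and $\gamma(K)\ge\diam K/4$ for every continuum $K$. For the next statement see \cite{T1} and \cite[Proposition~4.16 and Theorem~6.1]{T2}.

\begin{tolsa}
There is an absolute constant $C$ such that $\gamma(\bigcup_jX_j)\le C\sum_j\gamma(X_j)$ for every sequence of Borel sets $X_j$, and
\[
\gamma\Big(\Big\{a\in\C:\ \sup_{\rho>0}\Big|\int_{|w-a|>\rho}\frac{d\nu(w)}{a-w}\Big|>\kappa\Big\}\Big)\le\frac{C\|\nu\|}{\kappa}
\]
for every finite complex measure $\nu$ and every $\kappa>0$.
\end{tolsa}

Applying it to an atomic measure, we obtain the following.

\begin{cor}\label{cor:tolsa}
There is an absolute constant $C_0$ with the following property. Let $\sum_j|r_j|<\infty$ and let $K\subset\C$ be a continuum. If, for all but countably many $a\in K$, the series $\sum_jr_j/(a-w_j)$ converges absolutely and its sum has modulus greater than $\kappa$, then $\diam K\le C_0\kappa^{-1}\sum_j|r_j|$.\qed
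\end{cor}

A transcendental map is not uniformly continuous in the spherical metric. The following maximum principle makes up for this.

\begin{lem}\label{lem:max}
There is $\eps_0\in(0,1)$ with the following property. Let $W\subset\clC$ be a Jordan domain, and let $g$ be non-constant and meromorphic near $\overline W$, with $\diam_{sph}g(\overline W)\le\eps_0$. Suppose that $f\circ g$ is defined on $\partial W$ and maps it into an open spherical disc $D$ of radius at most $\eps_0$. Then $f\circ g$ is defined on $\overline W$ and maps it into $D$.
\end{lem}

\begin{proof}
Fix two values $a_1\ne a_2$, each with at least two preimages. Take $\eps_0$ so small that $\diam_{sph}f^{-1}(a_i)>\eps_0$ for $i=1,2$, and that a disc of radius $\eps_0$ contains at most one singular value and at most one of $a_1,a_2$.

The connected set $g(\partial W)$ lies in a component $V$ of $f^{-1}(D)$. Since $D$ contains at most one singular value, $f$ on $V$ is either conformally equivalent to a power map of the unit disc, or is a universal covering of a punctured disc. In both cases $V$ is simply connected, so $K=\clC\setminus V$ is connected. Moreover, $K$ contains $f^{-1}(a_1)$ or $f^{-1}(a_2)$, so $K\not\subset g(\overline W)$. The set $K\cap g(W)=K\cap g(\overline W)$ is open and closed in $K$, and hence is empty. Thus $g(\overline W)\subset V$.
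\end{proof}

The number $\eps_0$ is fixed from now on. Note that if all iterates are defined on an open set and map it to sets of spherical diameter at most $\eps_0$, then this set lies in $F$.

Our first application is the regularity of $J$ for the Dirichlet problem. This is not new, but the proof is short.

\begin{cor}\label{cor:barrier}
For every $c\in J$ there is a continuous function $u\ge0$ on $\clC$ which is harmonic in $F$ and equals $d(\cdot,c)$ on $J$.
\end{cor}

\begin{proof}
Suppose that $x\in J$, $Lr<\eps_0/2$, and the annulus $\{r<d(\cdot,x)<Lr\}$ lies in $F$. On this annulus the iterates omit three fixed points of the set $J$. By the Schwarz lemma, if $L$ exceeds a constant depending only on $f$, then each iterate maps the circle $\{d(\cdot,x)=\sqrt L\,r\}$ into a disc of radius $\eps_0/2$. By Lemma~\ref{lem:max} and induction, the same is true for the disc $\{d(\cdot,x)\le\sqrt L\,r\}$. Hence $x\in F$, a contradiction.

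So $J$ is uniformly perfect. By \cite{Po}, the logarithmic capacity of the part of $J$ within distance $r$ of any of its points is at least a constant times $r$, for small $r$. By Wiener's criterion, the Dirichlet problem in $F$ is solvable for all continuous data.
\end{proof}

\begin{defn}
A point $z\in\C\setminus\PP$ is \emph{admissible} if $\LL_1^nk_{0,1}(z)<\infty$ for every $n\ge1$.
\end{defn}

Clearly, the preimages of an admissible point are admissible. For rational maps the next formula is the one used in \cite{GX}.

\begin{lem}\label{lem:pf}
Let $z$ be admissible, $n\ge1$, and let $a,b\in\C$ be points at which $f^n$ is defined and different from $z$. Then
\begin{equation}\label{eq:pf}
\frac1{f^n(a)-z}-\frac1{f^n(b)-z}=\sum_{f^n(w)=z}\frac1{(f^n)'(w)}\Big(\frac1{a-w}-\frac1{b-w}\Big),
\end{equation}
and the series converges absolutely.
\end{lem}

\begin{proof}
The points $a,b$ are at a positive distance from $f^{-n}(z)$, so the bracket is $O(k_{0,1}(w))$. This gives absolute convergence. If $f$ is rational, then \eqref{eq:pf} is the partial fraction expansion of $1/(f^n-z)$.

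Let $f$ be transcendental and $n=1$. Put $\psi=1/(f-z)$ and choose $\rho$ with $\D(z,2\rho)\cap\Sing(f)=\emptyset$. For $w\in f^{-1}(z)$, let $h_w$ be the inverse branch on $\D(z,2\rho)$ with $h_w(z)=w$, and let $V_w=h_w(\D(z,\rho))$. The domains $V_w$ are disjoint and form a locally finite family in $\C$. Outside their union, $|\psi|\le1/\rho$.

All but at most one of the maps $h_w$ omit $0$. Applying the Koebe Distortion Theorem to $h_w$ and to $1/h_w$, we get
\[
\sum_w\int_{\partial V_w}\frac{|d\zeta|}{1+|\zeta|^2}\le C+C\sum_w\frac1{|f'(w)|(1+|w|^2)}<\infty.
\]
Let $W_R$ be the union of $\D(R)$ and the finitely many $V_w$ that meet $\partial\D(R)$. Then $|\psi|\le1/\rho$ on $\partial W_R$. The integral of $|d\zeta|/(1+|\zeta|^2)$ over $\partial W_R$ tends to $0$ as $R\to\infty$, since it is at most $2\pi/R$ plus the part of the above sum coming from $|\zeta|\ge R$. The residue theorem for $\psi(\zeta)/(\zeta-a)^2$ on $W_R$ therefore gives
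\[
\psi'(a)=-\sum_{f(w)=z}\frac1{f'(w)(a-w)^2},
\]
with locally uniform convergence off $f^{-1}(z)$. Integrating, we obtain \eqref{eq:pf} for $n=1$.

For $n>1$, apply this case to the finite points $f^{n-1}(a)$ and $f^{n-1}(b)$, and then apply the formula for $n-1$ to each point of $f^{-1}(z)$.
\end{proof}

We come to the main result of this section. It is essential that $\eta$ does not depend on $n$, and that only one value $z$ is needed.

\begin{prop}\label{prop:step}
For every $R>0$ and $0<\eps\le\eps_0$ there is $\eta>0$ with the following property. Let $y\in\C$, $s>0$, $n\ge1$, and suppose that
\begin{itemize}
\item $f^{n-1}$ is defined on $\clD(y,2s)$ and $\diam_{sph}f^{n-1}(\clD(y,2s))\le\eps_0$;
\item $\LL_1^nk_{y,s}(z)<\eta$ for some admissible $z\in\clD(R)$.
\end{itemize}
Then $f^n$ is defined on $\clD(y,s)$ and $\diam_{sph}f^n(\clD(y,s))\le\eps$.
\end{prop}

\begin{proof}
Put $B=\clD(y,2s)$, and $r_w=1/(f^n)'(w)$ for $w\in f^{-n}(z)$. Let $B'$ be the set of points of $B$ where $f^n$ is defined and different from $z$. Its complement in $B$ is countable. By Lemma~\ref{lem:pf}, there is $c\in\C$ such that for $a\in B'$,
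\[
\frac1{f^n(a)-z}=c+\Phi(a)+H(a),
\]
where
\[
\Phi(a)=\sum_{|w-y|<4s}\frac{r_w}{a-w},\qquad
H(a)=\sum_{|w-y|\ge4s}r_w\Big(\frac1{a-w}-\frac1{y-w}\Big).
\]
If $|w-y|<4s$, then $k_{y,s}(w)\ge1/(25s)$. If $|w-y|\ge4s$, then the bracket in $H(a)$ has modulus at most $4s/|w-y|^2\le7k_{y,s}(w)$. Hence
\[
\sum_{|w-y|<4s}|r_w|\le25s\eta,\qquad |H|\le7\eta\quad\text{on }B.
\]

The map $\zeta\mapsto z+1/\zeta$ is Lipschitz from the Euclidean to the spherical metric, with a constant depending only on $R$. So there is $\kappa=\kappa(R,\eps)>0$ such that it sends $\clD(c,2\kappa)$ into the open spherical disc $D$ of radius $\eps/2$ about $z+1/c$. Choose $\eta$ with $7\eta\le\kappa$ and $25C_0\eta<\kappa$.

Let $K$ be the compact set of points of $B$ at which $f^n$ is undefined or takes a value outside $D$. Then $|\Phi|>\kappa$ on $K\cap B'$. By Corollary~\ref{cor:tolsa}, every component of $K$ has diameter less than $s$.

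Suppose that $a\in K\cap\clD(y,s)$. The component of $K$ containing $a$ then lies in the interior of $B$. By Zoretti's theorem from plane topology, it is surrounded by a Jordan curve in $B\setminus K$. Lemma~\ref{lem:max}, applied to $g=f^{n-1}$ and the inside of this curve, shows that $a\notin K$. This contradiction proves that $K\cap\clD(y,s)=\emptyset$.
\end{proof}

\section{Subconformal measures}\label{sec:meas}

The only result of thermodynamical formalism that we use is the following, which is contained in \cite[Theorem~A]{PRS} for rational maps and in \cite[Theorem~A]{BKZ2} for the class $\SSS$.

\begin{pressure}
Let $t>0$. For all $z\in\C$ outside a set of Hausdorff dimension zero, $P(f,t,z)$ equals the supremum of the pressures of $f$ on the transitive isolated conformal repellers in $J$. Moreover, $\delta(f)=\dim_{hyp}J>0$.
\end{pressure}

The pressure on a repeller is non-positive when $t$ is at least its dimension. So $P(f,t)\le0$ for every $t\ge\delta(f)$, including $t=\delta(f)$.

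\begin{defn}
A non-zero Borel measure $m$ on $\C$ is \emph{$t$-subconformal} if
\[
m(\PP)=0,\qquad\int\frac{dm(w)}{(1+|w|^2)^t}<\infty,\qquad\int\LL_t\varphi\,dm\le\int\varphi\,dm
\]
for every Borel function $\varphi\ge0$.
\end{defn}

\begin{prop}\label{prop:exist}
For every $t\ge\delta(f)$ there is a $t$-subconformal measure.
\end{prop}

\begin{proof}
We first work on the sphere. Let $\LL$ be the operator defined like $\LL_t$, with $f^*$ in place of $f'$, at all points of $\clC\setminus\Sing(f)$. If $\varphi\ge0$ is continuous on $\clC$, then $\LL\varphi$ is lower semicontinuous on this open set. Moreover,
\begin{equation}\label{eq:blow}
\LL1(z)\to\infty\qquad\text{as }z\to v\in\Sing(f).
\end{equation}
This is clear if $v$ is a critical value. If $v$ is an asymptotic value, then $f$ has a logarithmic tract over $v$, and $z$ has a preimage $w$ in it with $|f^*(w)|\to0$ as $z\to v$, see \cite[Section~3]{BKZ2}.

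Choose $z_0\in\C\setminus\PP$ with $P(f,t,z_0)\le0$, and $n_0$ such that $\LL^n1(z_0)<\infty$ for $n\ge n_0$. For $\eps>0$ define a probability measure $\mu_\eps$ by
\[
\int\varphi\,d\mu_\eps=c_\eps\sum_{n\ge n_0}e^{-\eps n}\LL^n\varphi(z_0).
\]
Then $\mu_\eps(\PP)=0$ and $\int\LL\varphi\,d\mu_\eps\le e^\eps\int\varphi\,d\mu_\eps$ for $\varphi\ge0$. Let $\mu$ be a weak limit of $\mu_\eps$ along a sequence $\eps\to0$. Taking $\varphi=1$ and using \eqref{eq:blow}, we see that $\mu(\Sing(f))=0$. By lower semicontinuity,
\[
\int\LL\varphi\,d\mu\le\int\varphi\,d\mu
\]
for continuous $\varphi\ge0$, and hence for all Borel $\varphi\ge0$.

This inequality shows that every preimage of an atom of $\mu$ is an atom. It follows that $\mu(\PP)=0$. It also follows that $\mu(\C)>0$: if $\infty$ is an atom, then it is not a singular value, so it has a finite preimage. The restriction of $(1+|w|^2)^t\mu$ to $\C$ is the required measure.
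\end{proof}

The hypothesis $t\le1$ lets us compare $\LL_1$ with $\LL_t$. Indeed, in this range $(\sum x_j)^t\le\sum x_j^t$ for $x_j\ge0$, so $(\LL_1^n\varphi)^t\le\LL_t^n(\varphi^t)$. Integrating, we get the following.

\begin{lem}\label{lem:avg}
If $0<t\le1$ and $m$ is $t$-subconformal, then
\[
\int(\LL_1^n\varphi)^t\,dm\le\int\varphi^t\,dm
\]
for all $n\ge1$ and Borel $\varphi\ge0$. In particular, $m$-almost every point is admissible.\qed
\end{lem}

\section{Bowen's formula for the whole Julia set}\label{sec:A}

For a $t$-subconformal measure $m$, put
\[
M(y,s)=\int k_{y,s}^t\,dm.
\]
This is a smoothed version of the ratio $m(\D(y,s))/s^t$. Summation over dyadic annuli gives a constant $C_t$ such that, for any measure $m'$,
\begin{equation}\label{eq:dyadic}
m'(\D(y,\rho))\le\theta\rho^t\ \text{ for all }\rho\ge s
\quad\Longrightarrow\quad\int k_{y,s}^t\,dm'\le C_t\theta.
\end{equation}

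\begin{thm}\label{thm:key}
Let $0<t\le1$ and let $m$ be $t$-subconformal. Then there is $\eta_1>0$ such that $M(x,r)\ge\eta_1$ for all $x\in J\cap\C$ and $0<r\le\eps_0/8$.
\end{thm}

\begin{proof}
Fix $R$ with $m(\clD(R))>0$. Let $\eta$ be given by Proposition~\ref{prop:step} for this $R$ and $\eps=\eps_0/4$, and put $\eta'=\eta^tm(\clD(R))$. By Lemma~\ref{lem:avg}, if $M(y,s)<\eta'$, then for every $n$ there is an admissible $z\in\clD(R)$ with $\LL_1^nk_{y,s}(z)<\eta$.

Choose $\theta>0$ and then $\eta_1>0$ so that
\[
5^tC_t\theta<\eta'/2,\qquad7\eta_1<\eta'/2,\qquad250(\eta_1/\theta)^{1/t}<1.
\]
Suppose that $x\in\C$, $r\le\eps_0/8$ and $M(x,r)<\eta_1$. We shall show that $x\in F$.

\subsubsection*{Step $1$: choice of a disc}
Let $m'$ be the restriction of $m$ to $\D(x,4r)$. Its total mass is at most $(25r)^t\eta_1$. Let $X$ be the set of points $y$ such that $m'(\D(y,\rho))>\theta\rho^t$ for some $\rho>0$. By the Vitali covering lemma, $X$ is covered by discs $\D(y_j,5\rho_j)$ with $\sum\rho_j^t\le(25r)^t\eta_1/\theta$. Since $t\le1$,
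\[
\sum_j10\rho_j\le250r(\eta_1/\theta)^{1/t}<r.
\]
So there is a disc $\Delta=\D(x,\varrho)$ with $r<\varrho<2r$ whose boundary misses $X$.

For $y\in\Delta$ put $s(y)=\dist(y,\partial\Delta)/4$. If $\rho\ge s(y)$, then $\D(y,\rho)$ lies in a disc of radius $5\rho$ centred on $\partial\Delta$, so $m'(\D(y,\rho))\le5^t\theta\rho^t$. Outside $\D(x,4r)$ we have $k_{y,s(y)}\le7k_{x,r}$. Using \eqref{eq:dyadic}, we obtain
\begin{equation}\label{eq:whitney}
M(y,s(y))\le5^tC_t\theta+7\eta_1<\eta'\qquad\text{for every }y\in\Delta.
\end{equation}

\subsubsection*{Step $2$: induction}
We claim that every $f^n$ is defined on $\Delta$ and
\begin{equation}\label{eq:ind}
\diam_{sph}f^n(\clD(y,s(y)))\le\eps_0/4\qquad\text{for every }y\in\Delta.
\end{equation}
For $n=0$ this holds because $4s(y)\le2r\le\eps_0/4$. Assume it for $n-1$, and fix $y\in\Delta$. Every point $y'\in\clD(y,2s(y))$ has $s(y')\ge s(y)/2$. So a segment in this disc is covered by four discs $\clD(y',s(y'))$ centred on it, and therefore
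\[
\diam_{sph}f^{n-1}(\clD(y,2s(y)))\le\eps_0.
\]
By \eqref{eq:whitney} and Proposition~\ref{prop:step}, the claim holds for $n$.

Taking $y=x$ in \eqref{eq:ind}, we conclude that $x\in F$.
\end{proof}

\begin{proof}[Proof of Theorem~A]
Let $t=\delta(f)\le1$ and let $m$ be given by Proposition~\ref{prop:exist}. Let $x\in J\cap\C$, and suppose that $m(\D(x,\rho))\le\theta\rho^t$ for all $\rho\le\rho_0$. By \eqref{eq:dyadic}, the disc $\D(x,\rho_0)$ contributes at most $C_t\theta$ to $M(x,r)$. The contribution of its complement is $O(r^t)$. So Theorem~\ref{thm:key} gives $C_t\theta\ge\eta_1$, that is,
\[
\limsup_{\rho\to0}\frac{m(\D(x,\rho))}{\rho^t}\ge\frac{\eta_1}{C_t}\qquad\text{for every }x\in J\cap\C.
\]
By the density theorem \cite[Theorem~6.9]{Ma}, there is $C$ such that $\HH^t(J\cap X)\le Cm(X)$ for all Borel sets $X\subset\C$. Hence
\[
\int_{J\cap\C}\frac{d\HH^t(w)}{(1+|w|^2)^t}<\infty,
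\]
which says that $J$ has finite $t$-dimensional spherical measure. Thus $\dim_HJ\le\delta(f)=\dim_{hyp}J\le\dim_HJ$.
\end{proof}

\section{Rescaling at points with a tangent}\label{sec:flat}

In this section we assume that $\delta(f)\le1$ and that $J$ meets some rectifiable curve in a set of positive length. Let $\lambda$ be the restriction of $\HH^1$ to $J\cap\C$. It has no atoms, and $\int(1+|w|^2)^{-1}d\lambda<\infty$ by Theorem~A. Since $J$ is completely invariant, a change of variables gives $\int\LL_1\varphi\,d\lambda=\int\varphi\,d\lambda$. So $\lambda$ is itself $1$-subconformal. From now on $M$ refers to $m=\lambda$ and $t=1$.

A rectifiable curve is covered, up to a set of length zero, by countably many $C^1$ arcs. So, after an affine conjugacy, we have $\lambda(\Gamma)>0$, where $\Gamma$ is the graph of a $C^1$ function on $\R$ with derivative at most $1$ in modulus. Let $\tau(w)$ be the unit tangent to $\Gamma$ at $w$ with positive real part.

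\begin{lem}\label{lem:flat}
There are compact sets $E\subset E_1\subset J\cap\Gamma$ of positive length and a bounded Lipschitz domain $\Omega\subset F$ with $E_1\subset\partial\Omega$, such that all iterates are defined on $E$ and the following hold as $r\to0$, uniformly for $x\in E$:
\begin{itemize}
\item[(a)] the set $\D(x,r)\cap(J\cup\Gamma)\setminus E_1$ has length $o(r)$;
\item[(b)] every point of $J\cap\D(x,r)$ is within distance $o(r)$ of $\Gamma$;
\item[(c)] for each fixed $L\ge1$, $\displaystyle\int_{|w-x|\ge Lr}\frac{r\,d\lambda(w)}{|w-x|^2}\le\frac{16}L+o(1)$;
\item[(d)] $\D(x+ir,r/4)\subset\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
Let $X\subset J\cap\Gamma$ be any compact set of positive length. By \cite[Theorem~6.2]{Ma}, property (a), with $X$ in place of $E_1$, holds at almost every $x\in X$. Fix such a point. Then $\lambda(\D(x,r))\le4r$ for small $r$, and summing over dyadic annuli gives (c) at $x$.

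Suppose that (b) fails at $x$. Then there are $\theta\in(0,1)$ and $y_k\in J$ with $r_k=|y_k-x|\to0$ and $\dist(y_k,\Gamma)\ge\theta r_k$. By (a), $\lambda(\D(y_k,\theta r_k))=o(r_k)$. Fix $\sigma\in(0,1)$ and split the integral $M(y_k,\sigma r_k)$ into the parts over $\D(y_k,\theta r_k)$, over the rest of $\D(x,2r_k)$, and over the complement of $\D(x,2r_k)$. This gives
\[
M(y_k,\sigma r_k)\le o(1)+8\sigma/\theta^2+32\sigma.
\]
For small $\sigma$ this contradicts Theorem~\ref{thm:key}. So (b) holds at $x$.

By Egorov's theorem, (b) holds uniformly on a compact set $E_1\subset X$ of positive length. So there is $r_1>0$ such that, for $x\in E_1$, the cone
\[
V_x=\{w:\im(w-x)>2|\re(w-x)|\}
\]
does not meet $J\cap\D(x,r_1)$. Shrinking $E_1$, we may assume that $\diam E_1<r_1/10$. Fix $x_0\in E_1$, and let $\Omega$ be the part of $\bigcup_{x\in E_1}V_x$ below the line $\im w=\im x_0+r_1/2$. This is a bounded Lipschitz domain in $F$. Its boundary contains $E_1$, and (d) holds.

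Finally, apply the first paragraph to $X=E_1$. Discard the countably many points at which some iterate is undefined, and use Egorov's theorem again. We get a compact set $E\subset E_1$ of positive length on which (a), and hence (c), holds uniformly.
\end{proof}

\begin{defn}\label{def:resc}
A \emph{rescaling sequence} consists of points $x_k\in E$, radii $r_k\to0$ and integers $n_k\ge1$, such that $f^{n_k}$ is defined on $\D(x_k,r_k)$ and $\diam_{sph}f^{n_k}(\D(x_k,r_k))\le\eps_0$. We put
\[
T_k(\zeta)=x_k+r_k\tau(x_k)\zeta,\qquad G_k=f^{n_k}\circ T_k.
\]
\end{defn}

By Lemma~\ref{lem:flat}, the sets $T_k^{-1}(J)$ accumulate in $\C$ only on $\R$, and every real number is a limit of points of $T_k^{-1}(E_1)$. In particular, on each compact subset of $\C\setminus\R$ the maps $G_k$ are defined and omit $J$ for large $k$. By Montel's theorem, a subsequence of $G_k$ converges locally uniformly, in the spherical metric, on the connected set $\D(1)\cup(\C\setminus\R)$. We always pass to such a subsequence and call its limit $G$. The next two lemmas treat non-constant and constant limits.

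\begin{lem}\label{lem:circle}
If $G$ is non-constant, then $J$ is contained in a circle.
\end{lem}

\begin{proof}
Let $\Gamma'\subset\C$ be any compact $C^1$ arc, with unit tangent $\tau'$. Fix $\zeta\in\D(1)\setminus\R$ and put
\[
q(\xi)=\frac1{\zeta-\xi}-\frac1{\bar\zeta-\xi},\qquad
Q_k(z)=\tau'(z)\Big(\frac1{G_k(\zeta)-z}-\frac1{G_k(\bar\zeta)-z}\Big).
\]
Note that $q$ is purely imaginary on $\R$, and $|q(\xi)|\le8|\xi|^{-2}$ for $|\xi|\ge2$. For large $k$ the points $T_k(\zeta)$ and $T_k(\bar\zeta)$ lie in $F$. So Lemma~\ref{lem:pf} gives, for admissible $z\in J\cap\Gamma'$,
\[
Q_k(z)=\frac1{r_k}\sum_{f^{n_k}(w)=z}\frac{\sigma_k(w)\,q(T_k^{-1}w)}{|(f^{n_k})'(w)|},
\qquad\text{where }\ \sigma_k(w)=\frac{\tau'(f^{n_k}(w))}{\tau(x_k)}\,\frac{|(f^{n_k})'(w)|}{(f^{n_k})'(w)}.
\]
Since $\lambda$ is $1$-subconformal,
\begin{equation}\label{eq:Q}
\int_{\Gamma'}|\re Q_k|\,d\lambda\le\frac1{r_k}\int_{f^{-n_k}(\Gamma')}\big|\re\big(\sigma_k(w)\,q(T_k^{-1}w)\big)\big|\,d\lambda(w).
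\end{equation}

Fix $L\ge2$ and split the right-hand side into three parts, noting that $|\sigma_k|=1$.
\begin{itemize}
\item The part outside $\D(x_k,Lr_k)$ is at most $128/L+o(1)$, by (c).
\item On $J\cap\D(x_k,Lr_k)\setminus E_1$ the integrand is bounded, by (b). So this part tends to $0$, by (a).
\item At a non-isolated point $w$ of $E_1\cap f^{-n_k}(\Gamma')$, the derivative of $f^{n_k}$ sends the tangent of $\Gamma$ into the tangent of $\Gamma'$. So $\sigma_k(w)=\pm\tau(w)/\tau(x_k)$ at all but countably many points of this set. On $\Gamma\cap\D(x_k,Lr_k)$ we have $\tau(w)/\tau(x_k)\to1$ and $\im T_k^{-1}w\to0$ uniformly. So the integrand tends to $0$ uniformly there, and this part tends to $0$ too.
\end{itemize}
As $L$ is arbitrary, the left-hand side of \eqref{eq:Q} tends to $0$.

Apply Fatou's lemma, with $\zeta$ in a countable dense subset of $\D(1)\setminus\R$. We find that for $\lambda$-almost every $z\in\Gamma'$, the meromorphic function $\psi=\tau'(z)/(G-z)$ satisfies $\re\psi(\zeta)=\re\psi(\bar\zeta)$ on $\D(1)$, away from the poles. Then $\psi(\zeta)-\overline{\psi(\bar\zeta)}$ is meromorphic with zero real part, and so is constant. Therefore $\psi$ maps $(-1,1)$ into the union of a horizontal line and $\infty$. In other words, $G((-1,1))$ lies in a circle passing through $z$.

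Since $G$ is non-constant, this circle $C$ is determined by $G$. It depends neither on $z$ nor on $\Gamma'$. We have shown that $\lambda$-almost every point of every $C^1$ arc lies on $C$. Now every open set meeting $J$ contains a $C^1$ arc of positive $\lambda$-measure, namely the image of a suitable subarc of $\Gamma$ under an inverse branch of an iterate. So $J\cap C$ is dense in $J$, and $J\subset C$.
\end{proof}

\begin{lem}\label{lem:const}
If $G$ is a constant $c$, then for all $L,\theta>0$,
\[
\lambda\big(\{w\in\D(x_k,Lr_k):d(f^{n_k}(w),c)>\theta\}\big)=o(r_k).
\]
\end{lem}

\begin{proof}
We have $c=\lim f^{n_k}(x_k)\in J$. Let $u$ be the function from Corollary~\ref{cor:barrier}. Then $u\circ f^{n_k}$ is non-negative, bounded and harmonic in $\Omega$. It is continuous up to the boundary, except at countably many points, and equals $d(f^{n_k}(\cdot),c)$ on $E_1$.

Let $\omega_k$ be the harmonic measure of $\Omega$ at $y_k=x_k+ir_k$. The points $T_k^{-1}(y_k)=i/\tau(x_k)$ stay in a compact subset of $\C\setminus\R$, so $f^{n_k}(y_k)\to c$. Hence
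\[
\int_{E_1}d(f^{n_k}(w),c)\,d\omega_k(w)\le u(f^{n_k}(y_k))\to u(c)=0.
\]
By the theorem of Lavrentiev and Dahlberg \cite{Da}, harmonic measure in a Lipschitz domain is an $A_\infty$ weight with respect to length. In view of (d), this means that subsets of $\partial\Omega\cap\D(x_k,Lr_k)$ whose $\omega_k$-measures tend to $0$ have length $o(r_k)$. This proves the estimate for the points $w\in E_1$. The remaining points are covered by (a).
\end{proof}

\section{Bowen's dichotomy}\label{sec:B}

We keep the assumptions and notation of Section~\ref{sec:flat}. The following proposition plays the role that Proposition~\ref{prop:step} played in the proof of Theorem~A.

\begin{prop}\label{prop:step2}
Suppose that $J$ is not contained in a circle. Then there is $r_0>0$ with the following property. Let $x\in E$, $0<r\le r_0$ and $n\ge1$. Assume that for every $y\in J\cap\clD(x,r)$, the map $f^{n-1}$ is defined on $\clD(y,r/4)$ and
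\[
\diam_{sph}f^{n-1}(\clD(y,r/4))\le\eps_0.
\]
Then $f^n$ is defined on $\clD(x,r)$ and $\diam_{sph}f^n(\clD(x,r))\le\eps_0$.
\end{prop}

\begin{proof}
Otherwise there are counterexamples $(x_k,R_k,n_k)$ with $R_k\to0$. Let $r_k\in(0,R_k]$ be the largest radius such that $f^{n_k}$ is defined on the open disc $\D(x_k,r_k)$ and maps it to a set of spherical diameter at most $\eps_0$. This is a rescaling sequence. By Lemma~\ref{lem:circle}, its limit $G$ is a constant $c$.

It is enough to show that $G_k$ is eventually defined on $\clD(1)$ and tends to $c$ uniformly there. Indeed, for large $k$ this contradicts the maximality of $r_k$ if $r_k<R_k$, and the choice of the counterexample if $r_k=R_k$.

Choose a compact set $Z\subset J\cap\C$ with $\lambda(Z)>0$ and $c\notin Z$. For $y\in\clD(x_k,r_k)$ and $s=r_k/8$,
\[
\int_Z\LL_1^{n_k}k_{y,s}\,d\lambda\le\int_{f^{-n_k}(Z)}k_{y,s}\,d\lambda.
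\]
Fix $L\ge2$. Since $k_{y,s}\le8/r_k$, the part of the last integral over $\D(x_k,Lr_k)$ tends to $0$, by Lemma~\ref{lem:const}. The remaining part is at most $8/L+o(1)$, by Lemma~\ref{lem:flat}(c). So the integral tends to $0$, uniformly in $y$.

Almost every point of $Z$ is admissible. Hence, for each $\eps\in(0,\eps_0]$ and all large $k$, Proposition~\ref{prop:step} applies with $s=r_k/8$ at every $y\in J\cap\clD(x_k,r_k)$. Thus $f^{n_k}$ is defined on these discs $\clD(y,r_k/8)$, and
\begin{equation}\label{eq:small}
\diam_{sph}f^{n_k}(\clD(y,r_k/8))\to0
\end{equation}
uniformly in $y$.

We already know that $G_k\to c$ uniformly on $\{|\zeta|\le2,\ |\im\zeta|\ge1/16\}$. Let $\zeta\in\clD(1)$ with $|\im\zeta|\le1/16$. For all large $k$, independently of $\zeta$, there is $y\in J\cap\clD(x_k,r_k)$ with $|T_k^{-1}(y)-\re\zeta|\le1/100$. The disc $\clD(y,r_k/8)$ contains both $T_k(\zeta)$ and $T_k(\re\zeta+i/16)$. So \eqref{eq:small} gives the required uniform convergence.
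\end{proof}

\begin{proof}[Proof of Theorem~B]
Suppose that $\delta(f)\le1$ and that $J$ is not contained in a circle. By Theorem~A, $J$ has finite spherical length. A non-degenerate continuum of finite length contains a rectifiable arc, see \cite[Section~3.2]{Fa}. So under either hypothesis of the theorem, $J$ meets a rectifiable curve in a set of positive length, and Proposition~\ref{prop:step2} is available. We shall use it to find a point of $E$ in the Fatou set, which is absurd.

Almost every point of $E$ is a density point of $E$ in $\Gamma$. By Egorov's theorem, this holds uniformly on a subset of positive length. So we can choose distinct points $a,b\in E$, as close together as we wish, with the following property. If $s(y)=\min(|y-a|,|y-b|)$, then
\begin{equation}\label{eq:dense}
\dist(y,E)\le s(y)/1000\qquad\text{for all }y\in\Gamma\text{ between }a\text{ and }b.
\end{equation}
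Let $E^*$ be the set of points of $E$ strictly between $a$ and $b$. It is non-empty by \eqref{eq:dense}. We claim that if $|a-b|$ is small enough, then for all $n\ge0$ and $x\in E^*$, the map $f^n$ is defined on $\clD(x,s(x)/10)$ and
\begin{equation}\label{eq:final}
\diam_{sph}f^n(\clD(x,s(x)/10))\le\eps_0.
\end{equation}

This is clear for $n=0$. Assume it for $n-1$. Let $x\in E^*$, $r=s(x)/10$ and $y\in J\cap\clD(x,r)$. By Lemma~\ref{lem:flat}(b), there is $y'\in\Gamma$ with $|y-y'|\le r/10$. Since the slope of $\Gamma$ is at most $1$, all points of $\Gamma\cap\clD(x,2r)$ lie strictly between $a$ and $b$. So \eqref{eq:dense} gives a point $x'\in E^*$ with $|x'-y'|\le r/10$. Then $|x'-y|\le r/5$ and $s(x')\ge8r$, and consequently
\[
\clD(y,r/4)\subset\clD(x',s(x')/10).
\]
By the induction hypothesis at $x'$, the assumption of Proposition~\ref{prop:step2} is satisfied at $x$. This proves \eqref{eq:final} for $n$.

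By \eqref{eq:final}, $E^*\subset F$, contradicting $E^*\subset J$. Hence $\delta(f)>1$.
\end{proof}

\end{document}
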